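# Subadjunction and separation of tangent vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that the analogue of Fujita's very ampleness conjecture for klt pairs on projective manifolds is false, by a margin exponential in the dimension. The main point is an integrability estimate for an explicit weight attached to a monomial curve. We deduce that the conjecture also fails for the canonical bundle of factorial, terminal double covers of projective manifolds. The original conjecture, for manifolds without boundary, remains open.*

## §0 Introduction

We work over $\mathbb C$ and write line bundles additively. The main result of this article is the following.

**0.1 Theorem.** *For every $n\geq 4$ there exist a projective manifold $X$ of dimension $n$, an ample line bundle $L$ and a line bundle $G$ on $X$ such that:*

1) *$G\sim_{\mathbb Q}B$, where $B$ is an effective $\mathbb Q$-divisor and the pair $(X,B)$ is klt;*

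2) *the bundle $K_X+G+mL$ is not very ample for any integer*
$$m<\frac{2^{\,n-3}}{n-2}.$$

*The obstruction is a single tangent vector, independent of $m$.*

By 1), the bundle $G$ carries a semipositively curved singular metric $e^{-\varphi}$ which is locally integrable. Such twists are the usual setting for $L^2$ extension and for the positivity theorems of Berndtsson and Păun [2]. Fujita's conjecture [5] concerns the case $G=0$. It predicts that $K_X+mL$ is free for $m\geq n+1$ and very ample for $m\geq n+2$. The bound in 2) exceeds $n+2$ as soon as $n\geq 10$.

The freeness part of the conjecture is one of the main motivations for Kawamata's subadjunction theorem [9], of which [2] gives a metric version. Han [8] recently used subadjunction to obtain a linear bound, and a proof of the sharp bound is announced in [15]. For pairs one has the following result of Angehrn–Siu and Kollár.

**Theorem ([1], [10, 5.8 and 5.9]).** *Let $(X,B)$ be a projective klt pair of dimension $n$, and let $L$ be an ample line bundle. If $m\geq\binom{n+2}{2}$, then every line bundle numerically equivalent to $K_X+B+mL$ is free and separates points.*

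Much less is known about tangent vectors. The conjecture holds for surfaces by Reider [18], and Maşek [14] gave criteria for surfaces with boundary. Payne [16] proved a version for singular toric varieties, and Dao [3] treated projective bundles over curves. In arbitrary dimension, the bounds of Demailly [4] and Siu [19] concern $2K_X+mL$. In positive characteristic the conjecture is false [7].

Theorem 0.1 shows that, for pairs, tangent vectors really are harder to separate than points. For $n\geq 14$ it gives adjoint systems which are free and injective but not immersive, throughout a range of $m$ going from quadratic to exponential size.

The proof rests on a local statement. Fix $c\geq2$, and give the coordinates $z_0,\dots,z_c,y$ of $\mathbb C^{c+2}$ the weights $w_0,\dots,w_c,e$, where
$$w_i:=2^{c+1}-2^{c-i},\qquad d:=w_1+\dots+w_c,\qquad e:=d-w_0 .$$
Thus $w_0=2^c$, and $w_c$ and $d$ are odd. Put
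$$g_i:=z_i^2-z_0^2z_{i-1}\quad(1\leq i\leq c),\qquad \Pi:=z_1\cdots z_c .$$
The polynomial $g_i$ is homogeneous of weight $2w_i$. There is a unique polynomial $h(z)$, homogeneous of weight $2e$, such that
$$g_1\cdots g_c=\Pi^2-z_0^2h.\tag{1}$$

**0.2 Proposition.** *Let $0\leq b<1$ and $0\leq\theta<\theta_0:=\frac12+\frac1{4c}$. Then the function*
$$|z_0y-\Pi|^{-2b}\,|y^2-h|^{-2\theta}$$
*is locally integrable on $\mathbb C^{c+2}$.*

Here is how 0.1 follows. Consider the monomial curve $Z$ given by $z_i=s^{w_i}$, $y=s^e$. The number $e$ is not a sum of the $w_i$, so the coefficient of $s^e$ in $f|_Z$ equals $\partial f/\partial y(0)$. In a suitable compactification, line bundles of degree less than $e$ on $Z$ therefore cannot separate the vector $\partial/\partial y$. We construct a non-singular compactification with an ample bundle of degree one on $Z$. The adjoint class attached to the weight in 0.2 has degree on $Z$ close to
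$$e-1-(2\theta-1)\,2^c .$$
So the small excess of $\theta_0$ over $1/2$ is multiplied by $2^c$, the multiplicity of $Z$.

Our second result removes the boundary, at the price of very mild singularities.

**0.3 Theorem.** *For every $n\geq19$ there exist a projective manifold $P$ of dimension $n$, an ample line bundle $L$ on $P$ and a double cover $\pi:Y\to P$ such that:*

(a) *$Y$ is locally factorial and has terminal singularities, all of which are hypersurface double points;*

(b) *$K_Y+m\pi^\star L$ is not very ample for any integer $m\leq\max\big(n+2,\ 2^{\,n-9}/n^2\big)$.*

*If in* (b) *one only asks for $m\leq n+2$, then for $n$ large one can also arrange that*
$$\dim Y_{\rm sing}\leq\log_2n+O(\log\log n).$$

**Remarks.**

1) We do not settle the conjecture as Fujita stated it, for a manifold without boundary. Theorem 0.1 restricts the possible proofs: an argument which remains valid in the presence of a klt weight cannot give even a polynomial bound.

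2) We know of no earlier counterexample over $\mathbb C$ with a klt boundary on a manifold, or with terminal hypersurface singularities.

3) Several ingredients are classical. Making a very singular curve a fiber of degree one is Miranda's idea (see [13, §5.2]). Our family of curves is compactified as in Pinkham's work [17]. Adjoining $y=\Pi/z_0$ is an elementary case of the construction of Kustin and Miller [12]. The passage from 0.1 to 0.3 is based on the additivity of log canonical thresholds for sums in separate variables (cf. [10, §8]).

To prove 0.3, we write the negative part of the boundary as $\frac1r\operatorname{div}f$, where $r$ is a power of $2$ of size about $c$. We then take a branch divisor modelled on
$$f+u_1^4+u_2^8+\dots+u_{a-1}^{\,r},\qquad r=2^a .$$
The identity $\frac1r+\big(\frac14+\frac18+\dots+\frac1r\big)=\frac12$ transfers both the log canonicity and the degree on $Z$ to the double cover. Only $O(\log c)$ new variables are needed, so the bound remains exponential. Two further variables make the cover terminal.

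## §A. Proof of the first theorem

We prove 0.2 in A.1 and construct $X$ in A.2. We use two standard facts. In both, $N$ is a non-singular variety and $\Theta$ is an effective $\mathbb Q$-divisor on $N$.

- *Inversion of adjunction* [11, 5.50]. Let $Q\subset N$ be a normal prime divisor, not contained in $\operatorname{Supp}\Theta$. If $(Q,\Theta|_Q)$ is klt, then $(N,Q+\Theta)$ is plt near $Q$. In particular $(N,bQ+\Theta)$ is klt near $Q$ for $0\le b<1$.
- *Bertini's theorem for pairs* [11, 5.17]. If $(N,\Theta)$ is klt and $N'$ is a general member of a free linear system, then $N'$ is non-singular and $(N',\Theta|_{N'})$ is klt. The generality required depends only on $\operatorname{Supp}\Theta$.

### §A.1 The monomial curve and the integrability estimate

Let $R:=\mathbb C[z_0,\dots,z_c]/(g_1,\dots,g_c)$ and $C:=\operatorname{Spec}R$.

**A.1.1 Lemma.**

(i) *The substitution $z_i\mapsto s^{w_i}$ identifies $R$ with a subring of $\mathbb C[s]$ spanned by monomials, and $s^e\notin R$.*

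(ii) *The map $s\mapsto(s^{w_0},\dots,s^{w_c})$ is onto $C$, and $dg_1,\dots,dg_c$ are independent at each point of $C\setminus\{0\}$.*

*Proof.* The polynomial $g_i$ is monic of degree two in $z_i$ and involves only $z_0,\dots,z_i$. Hence the monomials $z_0^k\prod_{i\in I}z_i$, with $k\geq0$ and $I\subset\{1,\dots,c\}$, form a basis of $R$.

The weight of such a monomial is congruent to $-\sum_{i\in I}2^{c-i}$ modulo $2^c$. It therefore determines $I$, and then $k$. This proves that the substitution is injective. The weights congruent to $d$ modulo $w_0$ are the numbers $d+kw_0$ with $k\geq0$, so $e=d-w_0$ does not occur.

The parametrization is onto because $\mathbb C[s]$ is finite over $R$. In particular no coordinate vanishes on $C\setminus\{0\}$. The matrix $(\partial g_i/\partial z_j)_{1\leq i,j\leq c}$ is triangular with diagonal entries $2z_i$, and (ii) follows. ∎

*Proof of 0.2.* We may assume that $b,\theta$ are rational and that $\kappa:=2\theta-1$ is positive. The hypothesis on $\theta$ reads $2c\kappa<1$; in particular $\theta<1$. Put $\psi:=y^2-h$ and
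$$Q_0:=(z_0y=\Pi)\subset\mathbb C^{c+2}.$$
This hypersurface is irreducible. At a singular point, $y$, $z_0$ and two of $z_1,\dots,z_c$ vanish, so $Q_0$ is normal. Its canonical sheaf is generated by $\omega:=z_0^{-1}dz_0\wedge\dots\wedge dz_c$.

We claim that $(Q_0,\theta\operatorname{div}\psi)$ is klt. Equivalently, the measure $|\psi|^{-2\theta}|\omega|^2$ has finite mass on bounded subsets of $Q_0$.

We compute on the dense torus of $Q_0$ with coordinates $z_0,\dots,z_c$, and denote its Haar measure by $d\nu$. Up to a constant,
$$|\omega|^2=|\Pi|^2d\nu=|z_0y|^2d\nu .$$
Introduce the characters $\chi_i:=z_0^2z_{i-1}/z_i^2$, so that $g_i=z_i^2(1-\chi_i)$. By (1) and the equation of $Q_0$ we have
$$\psi=\frac{g_1\cdots g_c}{z_0^2}=y^2\prod_{i=1}^c(1-\chi_i),\qquad\qquad \prod_{i=1}^c\chi_i=\frac{z_0^{2c}}{z_c\,y}.$$
We use the second relation to eliminate $y$, and get
$$|\psi|^{-2\theta}|\omega|^2=\frac{|z_0|^2\,|y|^{-2\kappa}}{\prod_i|1-\chi_i|^{2\theta}}\,d\nu=|z_c|^{2\kappa}\,|z_0|^{2-4c\kappa}\prod_{i=1}^c\frac{|\chi_i|^{2\kappa}}{|1-\chi_i|^{2\theta}}\,d\nu .\tag{2}$$

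The map $z\mapsto(z_0,\chi_1,\dots,\chi_c)$ is an isogeny of tori, so it preserves the Haar measure up to a constant. On a bounded set we have $|z_0|,|z_c|\leq\rho$ for some $\rho$. The mass of (2) on this set is therefore at most a constant times
$$\int_{|z_0|\leq\rho}|z_0|^{-4c\kappa}\,d\lambda(z_0)\cdot\Big(\int_{\mathbb C}\frac{|\chi|^{2\kappa-2}}{|1-\chi|^{2\theta}}\,d\lambda(\chi)\Big)^c ,$$
where $d\lambda$ is the Lebesgue measure. The first integral converges because $2c\kappa<1$. The second converges at $0$ because $\kappa>0$, at $1$ because $\theta<1$, and at infinity because $\kappa<\theta$. This proves the claim.

By inversion of adjunction, $(\mathbb C^{c+2},bQ_0+\theta\operatorname{div}\psi)$ is klt near the origin. The pair is invariant under an action of $\mathbb C^\star$ with positive weights, so it is klt everywhere. This is the asserted integrability. ∎

### §A.2 The projective model and its adjoint systems

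Let $\tau=(\tau_0,\dots,\tau_c)$ be homogeneous coordinates on $\mathbb P^c$. For $1\leq i\leq c$, let $A_i(\tau)$ be a general form of degree $2w_i$. We denote by $H,F,S$ the standard basis of the character group of $(\mathbb C^\star)^3$, and let this torus act on the following variables.

| variable | $z_i$ | $\sigma$ | $\tau_j$ | $p$ | $y$ | $q$ |
|---|---|---|---|---|---|---|
| character | $w_iH$ | $H-F$ | $F$ | $S-2dF$ | $S+eH-2dF$ | $S-dH$ |

Let $\widehat V$ be the set of $(z,\sigma,\tau)$ such that $(z,\sigma)\neq0$, $\tau\neq0$ and
$$g_i(z)=\sigma^{2w_i}A_i(\tau),\qquad 1\leq i\leq c.\tag{3}$$
Its quotient $V$ by the first two factors of the torus is a closed subset of a weighted projective bundle over $\mathbb P^c$. We check that $V$ is a connected manifold of dimension $c+1$.

At a point of $\widehat V$ with $\sigma=0$ we have $z\in C\setminus\{0\}$, so that
$$\sigma=0\ \Longrightarrow\ z_0z_1\cdots z_c\neq0.\tag{4}$$
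Since $w_0$ and $w_c$ are coprime, it follows that the action on $\widehat V$ is free. By A.1.1(ii), $V$ is non-singular along $(\sigma=0)$, and $V\to\mathbb P^c$ is a submersion there. On the complement we may normalize $\sigma=1$. The equations (3) then define general members of free linear systems on $\mathbb C^{c+1}\times(\mathbb C^{c+1}\setminus\{0\})$, and Bertini's theorem applies.

Each component of a fiber of $V\to\mathbb P^c$ has positive dimension, so it meets $(\sigma=0)$. By A.1.1(ii), the fiber meets $(\sigma=0)$ in a single point, and at this point it is a non-singular curve. Hence all fibers are irreducible curves, and $V$ is connected.

Now let $\widehat X\subset\widehat V\times(\mathbb C^3\setminus\{0\})$ be defined, in the coordinates $(p,y,q)$ of the second factor, by
$$z_0y-\Pi p=\sigma^{2d}q,\tag{5}$$
and put $X:=\widehat X/(\mathbb C^\star)^3$. By (4), the coefficients of the linear equation (5) have no common zero. So $X\to V$ is a $\mathbb P^1$-bundle, and $X$ is a projective manifold of dimension $c+2$.

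Each character defines a line bundle on $X$, which we denote by the same symbol. Its sections are the regular functions on $\widehat X$ which are homogeneous of that character. For a rational combination of $H,F,S$ we write
$$\deg(\alpha H+\alpha'F+\alpha''S):=\alpha .$$
By adjunction, $K_X$ is the sum of the characters of the equations (3) and (5), minus the sum of the characters of the variables. Therefore
$$\deg K_X=(2d+d)-(w_0+d+1+e-d)=2d-1.\tag{6}$$

Put $A:=A_1\cdots A_c$. By (1), (3) and (5), we have on $\widehat X$
$$z_0^2\,(y^2-hp^2)=(z_0y-\Pi p)(z_0y+\Pi p)+p^2g_1\cdots g_c=\sigma^{2d}\big(Ap^2+2\Pi pq+\sigma^{2d}q^2\big).$$
Since $\sigma$ and $z_0$ have no common zero, the formula
$$\Psi:=\frac{y^2-hp^2}{\sigma^{2d}}=\frac{Ap^2+2\Pi pq+\sigma^{2d}q^2}{z_0^2}\tag{7}$$
defines a regular function on $\widehat X$. We obtain two effective divisors on $X$:
$$Q:=\operatorname{div}q\sim S-dH,\qquad D:=\operatorname{div}\Psi\sim 2S-2w_0H-2dF.\tag{8}$$

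**A.2.1 Lemma.** *The bundles $F$ and $2S$ are free, and so is $jH$ for all large $j$. Any combination of $H,F,S$ with three positive rational coefficients is ample.*

*Proof.* The assertion for $F$ is clear. By (4), $w_0H$ is generated by $z_0$ and the $(\sigma\tau_j)^{w_0}$, and $dH$ is generated by $\Pi$ and the $(\sigma\tau_j)^d$. As $w_0$ and $d$ are coprime, $jH$ is free for all large $j$.

The space $H^0(X,2S)$ contains
$$p^2\cdot H^0(4dF),\qquad q^2\cdot H^0(2dH),\qquad \Psi\cdot H^0(2w_0H+2dF).$$
If $p=q=0$ at some point, then $y\neq0$. So $z_0=0$ by (5), $\sigma\neq0$ by (4), and $\Psi\neq0$ by (7). Hence $2S$ is free.

A positive combination of $H,F,S$ is thus semiample, and it suffices to show that it is positive on every curve. The bundle $F$ is positive on the curves not contracted in $\mathbb P^c$. The bundle $H$ is positive on the fibers of $V\to\mathbb P^c$, and $S$ is positive on the fibers of $X\to V$. This covers all cases. ∎

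**A.2.2 Lemma.** *The pair $(X,bQ+\theta D)$ is klt for $0\leq b<1$ and $0\leq\theta<\theta_0$. Consequently $(X,Q+\theta D)$ is log canonical for $0\leq\theta\leq\theta_0$.*

*Proof.* Consider first, on $\mathbb C^{c+1}\times\mathbb P^1$ with coordinates $(z,[p:y])$, the divisor
$$b\operatorname{div}(z_0y-\Pi p)+\theta\operatorname{div}(y^2-hp^2).$$
It is klt on $(p\neq0)$ by 0.2. Along $(p=0)$ the first divisor is non-singular and the second is absent, so it is klt there too.

Take the product with $\mathbb C^{c+1}\setminus\{0\}$ and cut by the equations $g_i(z)=A_i(\tau)$. By Bertini's theorem the resulting pair is klt. It is the inverse image of $(X,bQ+\theta D)$ in a $\mathbb C^\star$-bundle over $X\cap(\sigma\neq0)$. This proves the lemma on that open set.

Near $(\sigma=0)$ the functions $z_0$ and $\Pi$ are units, and $[p:q]$ is a coordinate on the fibers of $X\to V$. On a fiber contained in $(\sigma=0)$, the section $z_0^2\Psi$ equals $p(Ap+2\Pi q)$, which has two simple zeros. So $D$ is non-singular at these points, and it remains to treat the points of $Q\cap(\sigma=0)$.

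Near such a point, $Q\to V$ is an isomorphism and $D|_Q=\operatorname{div}A$. This divisor is reduced with normal crossings, because the $A_i$ are general and $V\to\mathbb P^c$ is a submersion along $(\sigma=0)$. Since $\theta<1$, inversion of adjunction applies.

The last assertion of the lemma follows by passing to the limit. ∎

Fix a common zero $\tau^0\neq0$ of $A_1,\dots,A_c$. Let $\Gamma\simeq\mathbb P^1$ be the fiber of $X\to V$ over the point $z=0$, $\sigma=1$, $\tau=\tau^0$. By (5) we have $\Gamma\subset Q$, and $[p:y]$ is a coordinate on $\Gamma$.

**A.2.3 Lemma.** *Let $M$ be an integral combination of $H,F,S$ with $\deg M<e$. In the chart $p=1$, the restriction to $\Gamma$ of any section of $M$ is a polynomial in $y$ without linear term. In particular, the sections of $M$ do not embed $\Gamma$.*

*Proof.* Define $\iota:\mathbb C^2\setminus\{0\}\to\widehat X$ by
$$\iota(s,t):\qquad z_i=s^{w_i},\quad\sigma=t,\quad\tau=\tau^0,\quad p=1,\quad y=s^e,\quad q=0 .$$
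The equations (3) and (5) are satisfied. The map $\iota$ is equivariant for the scalar action on $\mathbb C^2$ and the action of the first factor of the torus. It parametrizes a rational curve $Z\subset X$, and $\deg M=M\cdot Z$.

Let $f$ be a section of $M$. Then $f\circ\iota$ is a homogeneous polynomial of degree $\deg M$, or zero. Hence the coefficient of $s^e$ in $f(\iota(s,1))$ vanishes.

The subscheme $(\sigma=p=1,\ \tau=\tau^0)$ of $\widehat X$ is $\operatorname{Spec}R[y]$. On it we write $f=\sum_jf_jy^j$ with $f_j\in R\subset\mathbb C[s]$. Then
$$f(\iota(s,1))=\sum_jf_j(s)\,s^{je},\qquad f|_\Gamma=\sum_jf_j(0)\,y^j .$$
By A.1.1(i), the monomial $s^e$ does not occur in $f_0$. So the coefficient of $s^e$ in the first sum is $f_1(0)$, and $f_1(0)=0$.

Thus the point $y=0$ of $\Gamma$ is either a base point of $M$, or a point where the differential of the map defined by $M$ vanishes on $T_\Gamma$. ∎

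*Proof of 0.1.* Take $c:=n-2$ and $L:=H+F+S$. This bundle is ample by A.2.1, and $\deg L=1$. Let $m_0$ be the largest integer strictly smaller than
$$(2\theta_0-1)w_0=\frac{2^c}{2c}=\frac{2^{\,n-3}}{n-2}.$$
Choose positive rational numbers $b<1$ and $\theta<\theta_0$ with $(2\theta-1)w_0-(1-b)d>m_0$, and put $B_0:=bQ+\theta D$. The pair $(X,B_0)$ is klt by A.2.2. By (6) and (8),
$$\deg(K_X+B_0)=2d-1-bd-2\theta w_0=e-1+(1-b)d-(2\theta-1)w_0<e-1-m_0 .$$

Let $M_0:=(e-1-m_0)H+j(F+S)$ with $j\gg0$. By A.2.1 the class $M_0-K_X-B_0$ is ample. Take a general member of a large and divisible multiple of this class, and divide it by that multiple. This gives an effective $\mathbb Q$-divisor $B_1$ such that $(X,B_0+B_1)$ is klt.

Put $B:=B_0+B_1$ and $G:=M_0-K_X\sim_{\mathbb Q}B$. For $m\leq m_0$ we have
$$\deg(K_X+G+mL)=e-1-m_0+m<e,$$
and A.2.3 completes the proof. ∎

## §B. Results for the canonical bundle

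We keep the notation of §A. We write $\operatorname{ld}(E;N,\Theta)$ for the log discrepancy of a divisor $E$ over $N$ with respect to the pair $(N,\Theta)$. Theorem 0.3 will follow from the next statement.

**B.0.1 Theorem.** *Let $c\geq2$, $k\geq2$ and $a$ be integers with $4c\leq2^a\leq2^{c+1}$, and let $n:=c+a+k+1$. There exist a projective manifold $P$ of dimension $n$, an ample line bundle $L$ on $P$ and a double cover $\pi:Y\to P$ such that:*

(a) *$Y$ is normal and locally factorial, and $\dim Y_{\rm sing}\leq c+1$;*

(b) *every divisor over $Y$ with center in $Y_{\rm sing}$ has log discrepancy at least $k$; in particular $Y$ is terminal;*

(c) *$K_Y+m\pi^\star L$ is not very ample for any integer $m\leq2^{\,c+1-a}-k$.*

### §B.1 The branch divisor and its singularities

Put $r:=2^a$ and $\theta:=\frac12+\frac1r$, so that $\theta\leq\theta_0$. The section $f:=q^{\,r}\,\Psi^{\,r/2+1}$ satisfies $\frac1r\operatorname{div}f=Q+\theta D$. By A.2.2, the pair $(X,\frac1r\operatorname{div}f)$ is log canonical. By (8), the character of $f$ is
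$$(2r+2)S-\beta H-(r+2)dF,\qquad\text{where }\ \beta:=rd+(r+2)w_0 .\tag{9}$$
Since $r$ divides $2w_0$, it divides $\beta$.

Let $\ell:=a-1+k$, and consider the exponents
$$(r_1,\dots,r_\ell):=(4,\,8,\,\dots,\,2^a,\ \underbrace{\beta,\dots,\beta}_{k\ \text{times}}),\qquad \nu_j:=\beta/r_j\in\mathbb N .$$
Let $P\to X$ be the $\mathbb P^\ell$-bundle with homogeneous coordinates $u_0,\dots,u_\ell$, where $u_0$ is a section of the tautological bundle $U$ and $u_j$ is a section of $U-\nu_jH$ for $j\geq1$. Then $\dim P=n$ and
$$K_P=K_X-(\ell+1)U+\Big(\sum_j\nu_j\Big)H.\tag{10}$$
We identify $X$ with the section $(u_1=\dots=u_\ell=0)$, on which $u_0$ trivializes $U$.

For all large $i$ the bundle $iU$ is free, being generated by $u_0^i$ and the spaces $u_j^i\cdot H^0(i\nu_jH)$. Hence
$$L:=H+F+S+U$$
is semiample. It is positive on every curve, so it is ample.

For a large integer $\rho$ we define
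$$\Lambda:=-\tfrac\beta2H+(r+1)S+\rho\,U .$$
By (9), the space $H^0(P,2\Lambda)$ contains
$$f\cdot H^0\big((r+2)dF+2\rho U\big)\qquad\text{and}\qquad u_j^{r_j}\cdot H^0\big((2r+2)S+(2\rho-r_j)U\big),\quad 1\leq j\leq\ell .$$
All the bundles in parentheses are free. So these subspaces span a linear system whose base ideal is
$$\mathfrak a=(f,u_1^{r_1},\dots,u_\ell^{r_\ell}).$$
Its base locus is $\Sigma:=\operatorname{Supp}(Q+D)\subset X$, which has dimension $c+1$. Let $\Delta$ be a general member of this system. It is non-singular outside $\Sigma$.

**B.1.1 Lemma.** *Every divisor $E$ over $P$ with center in $\Sigma$ satisfies $\operatorname{ld}(E;P,\frac12\Delta)\geq k$.*

*Proof.* Near $X$, the pair $\big(P,\frac1r\operatorname{div}f+\sum_{j\geq1}\operatorname{div}u_j\big)$ is locally the product of $(X,\frac1r\operatorname{div}f)$ with $\mathbb C^\ell$ and its coordinate hyperplanes. It is therefore log canonical, and
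$$\operatorname{ld}(E;P,0)\geq\frac1r\operatorname{ord}_Ef+\sum_{j=1}^{\ell}\operatorname{ord}_Eu_j .$$
We have $\operatorname{ord}_Ef\geq\operatorname{ord}_E\mathfrak a$. For $j\leq a-1$ we use $\operatorname{ord}_Eu_j\geq r_j^{-1}\operatorname{ord}_E\mathfrak a$, and for the last $k$ indices we use $\operatorname{ord}_Eu_j\geq1$. Since
$$\sum_{j=1}^{a-1}\frac1{r_j}=\frac12-\frac1r,\tag{11}$$
we obtain
$$\operatorname{ld}(E;P,0)\geq\tfrac12\operatorname{ord}_E\mathfrak a+k.\tag{12}$$

Let $\mu:P'\to P$ be a log resolution of $\mathfrak a$ which is an isomorphism over $P\setminus\Sigma$. Write $\mathfrak a\mathcal O_{P'}=\mathcal O(-\sum m_iE_i)$, so that $\mu^{-1}(\Sigma)=\bigcup E_i$. As $\Delta$ is general, we have $\mu^\star\Delta=\Delta'+\sum m_iE_i$, where $\Delta'+\sum E_i$ is reduced with simple normal crossings. By (12) applied to the $E_i$,
$$\mu^\star\big(K_P+\tfrac12\Delta\big)=K_{P'}+\tfrac12\Delta'+\sum(1-\lambda_i)E_i\qquad\text{with }\lambda_i\geq k .$$
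It follows that
$$\operatorname{ld}\big(E;P,\tfrac12\Delta\big)=\operatorname{ld}\Big(E;P',\tfrac12\Delta'+\sum E_i\Big)+\sum\lambda_i\operatorname{ord}_EE_i .$$
The first term is non-negative. The center of $E$ on $P'$ lies in some $E_i$, so the second term is at least $k$. ∎

Let $\pi:Y\to P$ be the double cover branched along $\Delta$. In the total space of $\Lambda$ it is given by $v^2=\delta$, where $\delta$ is an equation of $\Delta$.

The hypersurface $Y$ is non-singular outside $\pi^{-1}(\Sigma)$, a set of codimension $a+k\geq5$. Hence $Y$ is normal. It is irreducible because $\Delta$ is reduced and non-empty. By Grothendieck's theorem, a local complete intersection which is regular in codimension three is locally factorial [6, XI, 3.14]. This proves (a).

We have
$$K_Y=\pi^\star(K_P+\Lambda)\sim_{\mathbb Q}\pi^\star\big(K_P+\tfrac12\Delta\big).\tag{13}$$
A divisor $E'$ over $Y$ lies above a divisor $E$ over $P$, with some ramification index $\epsilon\geq1$. By [11, proof of 5.20],
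$$\operatorname{ld}(E';Y,0)=\epsilon\operatorname{ld}\big(E;P,\tfrac12\Delta\big).$$
So (b) follows from B.1.1.

### §B.2 The degree of $K_Y$ along the curve $Z$

We continue to write $\deg$ for the coefficient of $H$. By (11), $\sum\nu_j=\beta\big(\frac12-\frac1r\big)+k$. Together with (6), (9) and (10), this gives
$$\deg(K_P+\Lambda)=2d-1+k-\frac\beta r=e-1+k-2^{\,c+1-a}.$$

Let $m\leq2^{\,c+1-a}-k$. The restriction of $K_P+\Lambda+mL$ to $X$ is then an integral combination of $H,F,S$ of degree less than $e$. By A.2.3, the sections of $K_P+\Lambda+mL$ do not embed $\Gamma$.

Since $\Gamma\subset Q\subset\Sigma\subset\Delta$, the curve $\Gamma$ lifts isomorphically to a curve $\Gamma'$ in the ramification divisor $(v=0)$ of $Y$. By (13), every section of $K_Y+m\pi^\star L$ has the form
$$\pi^\star s_1+v\,\pi^\star s_2,\qquad s_1\in H^0(P,K_P+\Lambda+mL),\quad s_2\in H^0(P,K_P+mL).$$
Its restriction to $\Gamma'$ is $s_1|_\Gamma$. Thus $K_Y+m\pi^\star L$ does not embed $\Gamma'$. This proves (c), and completes the proof of B.0.1. ∎

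*Proof of 0.3.* Let $n\geq19$. Take $k:=2$, let $a$ be the least integer with $2^a\geq4(n-a-3)$, and put $c:=n-a-3$. Then $a\geq6$, and $2^a<8n$ by minimality. Therefore
$$2^{\,c+1-a}-2=2^{\,n-2a-2}-2>\frac{2^{\,n-8}}{n^2}-2\geq\frac{2^{\,n-9}}{n^2}.$$
In particular $a\leq c+1$, so B.0.1 applies.

For $n\geq23$ the last term is at least $n+2$. For $19\leq n\leq22$ we have $a=6$, and $2^{\,n-14}-2\geq30>n+2$. This proves (a) and (b).

For the last assertion, let $c\geq2$ be the least integer with $2^c\geq8cn$, so that $c=\log_2n+O(\log\log n)$. Let $a$ be the least integer with $2^a\geq4c$, and put $k:=n-c-a-1$. For $n$ large we have $k\geq2$. Since $2^a<8c$,
$$2^{\,c+1-a}-k>2n-k\geq n+2 .$$
So B.0.1 applies, and gives $\dim Y_{\rm sing}\leq c+1$. ∎

**B.2.1 Remark.** Let $Y'\to Y$ be a resolution, and let $\pi':Y'\to P$ be the induced map of projective manifolds. Since $Y$ is terminal, $\pi'_\star K_{Y'}=K_P\oplus(K_P+\Lambda)$. This direct image is locally free of rank two, and its twist by $mL$ fails to generate $1$-jets for $m$ in the range of B.0.1(c).

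**B.2.2 Remark.** Both constructions depend on divisors which are very negative on $Z$: we have $Q\cdot Z=-d$, $D\cdot Z=-2w_0$ and $\Delta\cdot Z=-\beta$. The boundary $B_0$ therefore cannot be absorbed into a small multiple of $L$. The lift of $Z$ to $Y$ lies in the singular locus, and on a resolution of $Y$ the inverse image of $L$ is no longer ample. For these reasons the examples do not decide the non-singular case without boundary.
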